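# The competitive ratio of nested convex body chasing

Claude

*Autonomous unpublished manuscript*

## Abstract

We prove that the optimal competitive ratio for chasing nested convex bodies in $d$-dimensional Euclidean space is $\Theta(\sqrt d)$. This closes the gap between the lower bound of Friedman and Linial and the $O(\sqrt{d\log d})$ upper bound of Bubeck, Klartag, Lee, Li and Sellke. We also find the optimal order in $\ell_p^d$ for every fixed $p>1$. For an arbitrary norm we determine the ratio up to a factor $O(\log^2 d)$, which disproves a conjecture of the same five authors. The algorithm selects points in the epigraphs of convex functions attached to the requests, and its last step adapts a Steiner selection of Misztela from Hamilton–Jacobi theory.

## 1. Introduction

Let $X=(\mathbb R^d,\|\cdot\|)$, $d\ge2$, have unit ball $B$. A player starts at $x_0=0$ and receives nonempty closed convex sets $K_1\supseteq K_2\supseteq\dots\supseteq K_T$ one at a time. After seeing $K_t$, the player chooses $x_t\in K_t$ and pays $\|x_t-x_{t-1}\|$. The offline optimum is $\operatorname{dist}(0,K_T)$.

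Let $N(X)$ be the infimum of the numbers $N$ for which some online algorithm pays at most $N\operatorname{dist}(0,K_T)$ on every such sequence, of any length.

### Previous results

Friedman and Linial [FL] introduced convex body chasing. Their lower bound uses nested sets and gives $N(\ell_2^d)\ge\sqrt d$. Bansal et al. [BBEKU] proved that the nested ratio is finite. Argue et al. [ABCGL] proved $N(X)=O(d\log d)$, and Sellke [S] proved $N(X)\le d$.

The best known sublinear bounds are due to Bubeck, Klartag, Lee, Li and Sellke [BKLLS]. Let $D(X)$ be the infimum of those $D$ for which some $1$-strongly convex function on $X$ takes values in $[0,D]$ on $B$. They proved
$$N(X)=O\big(\sqrt{d\,D(X)\log d}\big),\qquad N(\ell_p^d)=\Omega\big(\max\{\sqrt d,\,d^{1-1/p}\}\big).\tag{1}$$
In particular $N(\ell_2^d)=O(\sqrt{d\log d})$. They conjectured that their upper bound is "nearly tight in a general normed space" [BKLLS, §5].

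For bounded horizons, the Euclidean ratio is $O(\sqrt{d\log T})$ [BKLLS, AGGT, S]. Martínez-Rubio and Guzmán [MG] treat $\ell_p$ geometries with $T\le d$, up to logarithms. Without the nesting assumption, the ratio is $\Theta(d)$ in every norm, by [S] and the recent lower bound of Christianson [C]. That lower bound does not apply to nested requests.

### New results

Define
$$V(X)=\sup\ \mathbb E\sum_{t=1}^d\|M_t-M_{t-1}\|,$$
where the supremum is over $B$-valued martingales $M_0,\dots,M_d$ on finite probability spaces. The number of steps equals the dimension. Throughout, $C$ denotes absolute constants.

**Theorem A.** For every $d$-dimensional normed space,
$$\tfrac12\sqrt d\le N(X)\le C\,V(X)\le C\sqrt{2d\,D(X)}.$$
In particular, $N(\ell_2^d)=\Theta(\sqrt d)$.

For $\ell_p^d$ this gives the following bounds.

| Range of $p$ | Lower bound (1) | Upper bound in [BKLLS] | This paper |
|---|---|---|---|
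| $2\le p<\infty$ | $\Omega(d^{1-1/p})$ | $O(d^{1-1/p}\sqrt{\log d})$ | $O(d^{1-1/p})$ |
| $1<p\le2$ | $\Omega(\sqrt d)$ | $O(\sqrt{d\log d/(p-1)})$ | $O(\sqrt{d/(p-1)})$ |
| $p=1$ | $\Omega(\sqrt d)$ | $O(\sqrt d\,\log d)$ | $O(\sqrt{d\log d})$ |

Let $G$ be a standard Gaussian vector and let $h_K$ be the support function of $K$. Define
$$w(X)=\min\{\mathbb E\,h_{B'}(G):\ B'\text{ is a linear image of }B\text{ containing the Euclidean unit ball}\}.$$

**Theorem B.** For every $d$-dimensional normed space,
$$\frac{w(X)}{C\log^{3/2}d}\le N(X)\le C\,w(X)\sqrt{\log d}.$$

**Corollary C.** There are spaces with $\sqrt{d\,D(X)}=\Omega(d^{3/4})$ and $N(X)=O(\sqrt{d\log d})$. Thus the conjecture of [BKLLS] fails by a polynomial factor.

A factor $\sqrt{\log d}$ remains open for $\ell_1^d$. We make no claim about running time.

### Method

Misztela [Mi] constructs regular representations of Hamiltonians whose Lagrangians are discontinuous. He selects points from the *epigraph* of the Lagrangian instead of its graph. An inequality between dual functions shows that one epigraph lies in another, up to a horizontal and a vertical error. The selection is the Steiner point of the intersection with a ball.

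We use this Steiner selection in the last step of our algorithm, and our epigraph inclusion resembles his. To each request $K$ we attach a convex function $L_K$ with $\{L_K\le1\}\subseteq K$, and a potential $P(K)$. When the potential rises by $\varepsilon$, the part of the epigraph below height $1$ moves by about $\varepsilon^{1/13}$ vertically and $\varepsilon^{14/13}$ horizontally (Proposition 6). The player pays only for horizontal motion. Since $14/13>1$, the costs of the corrections at different scales form a convergent series.

The potential refines the weighted volume of a padded request used in [BKLLS]. There, each of about $\log d$ length scales contributes about $d$ to the potential. We give finer scales geometrically smaller weights, using an iterated soft minimum like the Parisi recursion for spin glasses.

## 2. Preliminaries

Write $|\cdot|$ for the Euclidean norm and $\|u\|_*=h_B(u)$ for the dual norm. Put $V=V(X)$ and $w=w(X)$.

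John's theorem gives $w\le d$. Every point $y$ of a symmetric body $B'$ satisfies $\sqrt{2/\pi}\,|y|\le\mathbb Eh_{B'}(G)$, so the minimum defining $w$ is attained. Choose coordinates in which $B$ attains it. Then
$$\|x\|\le|x|\le2d\|x\|,\qquad |u|\le\|u\|_*,\qquad 1\le w=\mathbb E\|G\|_* .\tag{2}$$

Besides the Prékopa–Leindler and Pinsker inequalities, we use three known facts.

* **Steiner point** (see [BKLLS, §2]). For nonempty compact convex $K$, the point $\operatorname{st}(K)=d\int_{S^{d-1}}v\,h_K(v)\,dv$ lies in $K$. Here $dv$ is the uniform probability measure.
* **Wills functional** [Mc, V]. For nonempty compact convex $K$,
$$(2\pi)^{-d/2}\int\exp\Big(-\tfrac12\min_{y\in K}|g-y|^2\Big)dg\le\exp\big(\mathbb Eh_K(G)\big).\tag{3}$$
* **Pisier's $K$-convexity bound** [P2, Ch. 2]. If $f:\mathbb R^d\to B$ is measurable and $A=\mathbb E[f(G)G^{\mathsf T}]$, then
$$\mathbb E\|AG\|\le C\log d.\tag{4}$$

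For $K'\subseteq K$ we have $|\operatorname{st}(K)-\operatorname{st}(K')|\le d\int(h_K-h_{K'})\,dv$. The integral $\int h_K\,dv$ is nonnegative and translation invariant. Telescoping and using (2), nested compact convex sets $Q_i$ inside a ball $y+rB$ satisfy
$$\sum_i\|\operatorname{st}(Q_{i+1})-\operatorname{st}(Q_i)\|\le2d^2r.\tag{5}$$

**Reduction to bounded requests** (cf. [ABCGL]). Suppose nested compact convex subsets of $B$ can always be chased from $0$ at total cost at most $M$. Then
$$N(X)\le4(M+1).\tag{6}$$
To see this, stay at $0$ while it is feasible. Afterwards chase $K_t\cap b_tB$, where $b_t$ is the least integer power of $2$ with $b_t\ge\operatorname{dist}(0,K_t)$. Restart from $0$ whenever $b_t$ changes. A phase of radius $b$ costs at most $(M+1)b$, including the return to $0$. The radii sum to at most $4\operatorname{dist}(0,K_T)$.

Clearly $1\le V\le2d$. Put
$$R=\frac d{2V}\in\Big[\frac14,\frac d2\Big],\qquad \Omega=\operatorname{int}(RB).$$
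The next lemma is a variant of Pisier's martingale renorming [P1].

**Lemma 1.** There is a continuous convex function $\varphi:\Omega\to[0,d]$ such that
$$\tfrac12\varphi(z)+\tfrac12\varphi(z')-\varphi\big(\tfrac{z+z'}2\big)\ge\tfrac12\|z-z'\|-1\qquad(z,z'\in\Omega).$$

*Proof.* Consider $\Omega$-valued martingales of any finite length with $M_0=z$ and $M_{t+1}=M_t\pm v_t$. The signs are independent and fair, and $v_t$ is determined by the earlier signs. Let $\gamma(z)$ be the supremum of $\mathbb E\sum_t(\|v_t\|-1)_+$ over these martingales.

We claim that $\gamma\le d$. Call a step *long* if $\|v_t\|>1$. Group the long steps into consecutive blocks of $d$, the last possibly incomplete. Let $p_j$ be the probability that block $j$ starts.

Whether a step is long is known before it is taken. So the times just before and just after each long step are stopping times; use the terminal time if that step never occurs. Conditionally on block $j$ starting, sampling at its stopping times gives a martingale in $RB$ with fewer than $2d$ steps. Its expected variation is at most $2RV=d$.

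Hence the expected total length of the steps in block $j$ is at most $dp_j$. Their expected number is at least $dp_{j+1}$. So $\mathbb E\sum_t(\|v_t\|-1)_+\le\sum_jd(p_j-p_{j+1})\le d$, which proves the claim.

Prefixing a step from the midpoint to $z$ or $z'$ gives
$$\gamma\big(\tfrac{z+z'}2\big)\ge\tfrac12\gamma(z)+\tfrac12\gamma(z')+\big(\tfrac12\|z-z'\|-1\big)_+ .$$
Take $\varphi=d-\gamma$. It is bounded and midpoint convex on an open convex set, hence convex and continuous. ∎

## 3. The potential

We use one construction with two choices of parameters:

* **Case A** (for Theorem A): $\tau=1$ and $\beta=0$.
* **Case B** (for Theorem B): $\tau=1/d$ and $\beta=1/R$.

Set
$$q=1+\lceil14\log_2(1/\tau)\rceil,\qquad n=q+\lceil2\log_2d\rceil,$$
$$c_0=1,\qquad c_k=\tau2^{-k},\qquad\sigma_k=2^{-15(k-1)}\qquad(k\ge1).$$
For $k\ge0$ put $\rho_k=\sigma_{k+1}/c_{k+1}=2^{1-14k}/\tau$. Note that $\sum_{k\ge1}c_k=\tau\le1$.

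We work with variables $z=(z_0,z_1,\dots,z_n)\in\mathbb R^d\times\Omega^n$. Let $\nu_0$ be $(2\pi)^{-d/2}$ times Lebesgue measure. For $k\ge1$, let $\nu_k$ be the uniform probability measure on $\Omega$.

An *energy* is a Borel function $U(z)\in(-\infty,\infty]$ with $U(z)\ge\alpha|z_0|^2-\alpha'$ for some $\alpha,\alpha'>0$. Put $U^{(n)}=U$ and, for $k=n,\dots,0$,
$$U^{(k-1)}(z_0,\dots,z_{k-1})=-c_k\log\int e^{-U^{(k)}(z_0,\dots,z_k)/c_k}\,d\nu_k(z_k).$$
Define $F(U)=U^{(-1)}\in(-\infty,\infty]$. Each step is monotone and commutes with adding a function of the earlier variables.

If $F(U)<\infty$, define a probability measure $\mu_U$ by drawing $z_0,\dots,z_n$ in order. Given the earlier variables, $z_k$ has $\nu_k$-density
$$\exp\big((U^{(k-1)}-U^{(k)})/c_k\big).$$
All the $U^{(k)}$ are finite $\mu_U$-almost surely, and $z_0$ has Gaussian tails.

**Lemma 2.** Let $U,U',U''$ be energies.

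(a) If $F(U)<\infty$ and $f$ is a Borel function with values in $(-\infty,\infty]$ satisfying $f\ge-\alpha(1+|z_0|)$ for some $\alpha$, then
$$F(U+f)\le F(U)-\log\mathbb E_{\mu_U}e^{-f}.$$

(b) If $U'\ge U$ and $F(U')=F(U)+\varepsilon<\infty$, then the laws of $(z_0,\dots,z_k)$ under $\mu_U$ and $\mu_{U'}$ are at total variation distance at most $\sqrt{\varepsilon/(2c_k)}$.

(c) If $0<\lambda<1$ and $U''(\lambda z+(1-\lambda)z')\le\lambda U(z)+(1-\lambda)U'(z')$ for all $z,z'$, then
$$F(U'')\le\lambda F(U)+(1-\lambda)F(U').$$

*Proof.* (a) Put $f_k=(U+f)^{(k)}-U^{(k)}$. By the definitions, and because $c_k\le1$,
$$e^{-f_{k-1}}=\big(\mathbb E_{\mu_U}[e^{-f_k/c_k}\mid z_{<k}]\big)^{c_k}\ge\mathbb E_{\mu_U}[e^{-f_k}\mid z_{<k}].$$
Iterate over $k$.

(b) Put $f_j=U'^{(j)}-U^{(j)}\ge0$, so that $f_{-1}=\varepsilon$. The conditional law of $z_j$ under $\mu_{U'}$ has density $e^{(f_{j-1}-f_j)/c_j}$ with respect to the one under $\mu_U$. Its relative entropy is therefore
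$$I_j=\big(f_{j-1}-\mathbb E_{\mu_{U'}}[f_j\mid z_{<j}]\big)/c_j\ge0 .$$
Inductively every $f_j$ is $\mu_{U'}$-integrable, and
$$\sum_{j\le k}c_j\,\mathbb E_{\mu_{U'}}I_j=\varepsilon-\mathbb E_{\mu_{U'}}f_k\le\varepsilon.$$
Since $c_j\ge c_k$ for $j\le k$, the chain rule bounds the relative entropy of the two marginals by $\varepsilon/c_k$. Apply Pinsker's inequality.

(c) The Prékopa–Leindler inequality in the variable $z_k$ carries the hypothesis from level $k$ to level $k-1$. Apply it for $k=n,\dots,0$. ∎

Let $Y(z)=\sum_{k=1}^n\sigma_kz_k$, which is bounded. For a closed convex set $K$ define the convex energy
$$U_K(z)=\begin{cases}\tfrac12|z_0-\beta Y(z)|^2+\sum_{k=1}^nc_k\varphi(z_k)&\text{if }Y(z)\in K,\\ +\infty&\text{otherwise.}\end{cases}$$
The **potential** is $P(K)=F(U_K)$. It is nondecreasing as $K$ shrinks. When it is finite, write $\mu_K=\mu_{U_K}$ and $m_K=\mathbb E_{\mu_K}Y$. Under $\mu_K$ we have $Y\in K$ almost surely. In Case A, $z_0$ is an independent Gaussian and plays no role.

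**Lemma 3 (range).** Let $\kappa=\sigma_{n+1}R/2$. Suppose $y\in\frac R2B$ and $y+\kappa B\subseteq K\subseteq RB$. Then $P(K)\in[0,15d]$ in Case A, and $P(K)\in[-w,15]$ in Case B.

*Proof.* We have $U_K\ge\frac12\min_{v\in\beta RB}|z_0-v|^2$. This gives the lower bounds, using (3) in Case B.

For the upper bounds, put $v_k=(y-\sum_{1\le j<k}\sigma_jz_j)/\sigma_k$. Then $v_1=y$ and $v_{k+1}=2^{15}(v_k-z_k)$. If $\|v_k\|\le R/2$, the points $z_k$ with $\|v_{k+1}\|\le R/2$ form a ball of radius $2^{-16}R$ inside $\Omega$. This ball has $\nu_k$-measure $2^{-16d}$.

If $\|v_{n+1}\|\le R/2$, then $\|Y-y\|\le\kappa$. Hence $Y\in K$, and by (2), $|\beta Y-\beta y|\le d\,2^{-15n}\le d^{-1/2}$. Restricting each integral to the ball just described gives
$$U_K^{(0)}(z_0)\le\tfrac12\big(|z_0-\beta y|+d^{-1/2}\big)^2+\sum_{k=1}^nc_k(d+16d\log2).$$
The sum is at most $13\tau d$. By Jensen's inequality,
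$$P(K)\le13\tau d-\log\mathbb Ee^{-|G|/\sqrt d-1/(2d)}\le13\tau d+2.\qquad∎$$

## 4. Stability of the epigraphs

In this section $K'\subseteq K$ are compact convex sets of finite potential. Write $\mu=\mu_K$, $\mu'=\mu_{K'}$ and $\varepsilon=P(K')-P(K)$. Fix $u$ with $\|u\|_*=1$ and put
$$\xi=u\cdot Y,\qquad m=\mathbb E_\mu\xi,\qquad a=\mathbb E_\mu|\xi-m|,\qquad s=\|\xi-m\|_{L^2(\mu)}.$$
Define $m',a',s'$ in the same way from $\mu'$.

The first lemma says that the fine variables have little effect on $\xi$. It follows Maurey's derivation of concentration from the Prékopa–Leindler inequality [Ma].

**Lemma 4.** We have $\|m_K-m_{K'}\|\le\rho_0(2+\varepsilon)$. If $\varepsilon\le1$ and $1\le k\le n$, there is a function $\zeta$ of $(z_0,\dots,z_k)$ with
$$\|\xi-\zeta\|_{L^2(\mu)}\le7\rho_k,\qquad\|\xi-\zeta\|_{L^2(\mu')}\le7\rho_k .$$

*Proof.* For $0\le k\le n$ let $\eta=\sum_{j>k}\sigma_j\,u\cdot z_j$ and $f=\pm\eta/\rho_k$. Since $\sigma_j\le\rho_kc_j$ for $j>k$,
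$$|f(z)-f(z')|\le\sum_{j=1}^nc_j\|z_j-z_j'\|.$$
Lemma 1, the bound $\sum_{j\ge1}c_j\le1$ and the inequality $U_K\le U_{K'}$ now give
$$U_K\big(\tfrac{z+z'}2\big)-1\le\tfrac12(U_K+f)(z)+\tfrac12(U_{K'}-f)(z').$$
Apply Lemma 2(c), and then Lemma 2(a) to both terms on the right. This yields $\mathbb E_\mu e^{-f}\cdot\mathbb E_{\mu'}e^f\le e^{2+\varepsilon}$. By Jensen's inequality in the first factor,
$$\mathbb E_{\mu'}\exp\big(\pm(\eta-\mathbb E_\mu\eta)/\rho_k\big)\le e^{2+\varepsilon}.\tag{7}$$

For $k=0$ we have $\eta=\xi$, so $|m-m'|\le\rho_0(2+\varepsilon)$. As $u$ is arbitrary, the first claim follows.

For the second claim take $\zeta=\xi-\eta+\mathbb E_\mu\eta$. The bound under $\mu'$ follows from (7), since $x^2\le e^x+e^{-x}$ and $2e^3<49$. The bound under $\mu$ is the case $K'=K$. ∎

The measure $\mu$ need not be log-concave. The next lemma replaces Borell's comparison of moments for log-concave measures.

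**Lemma 5.** For $1\le k\le n$ we have $s\le Cc_k^{-2}(a+\rho_k)$.

*Proof.* For $b\in\mathbb R$ let
$$K_b=K\cap\{y:u\cdot y\ge m+b\},\qquad\Gamma(b)=P(K_b)-P(K)\in[0,\infty].$$
The function $\Gamma$ is nondecreasing. It is convex by Lemma 2(c), because $U_{K_b}(z)$ is jointly convex in $(z,b)$. Apply Lemma 2(a) with $f=0$ on $\{\xi\ge m+b\}$ and $f=\infty$ elsewhere. This gives
$$\mu(\xi\ge m+b)\le e^{-\Gamma(b)}.\tag{8}$$

Put $\Delta=100(a+\rho_k)$. We claim that $\Gamma(\Delta)>c_k/2$. Suppose not, and apply Lemma 4 with $K'=K_\Delta$. Since $\xi\ge m+\Delta$ holds $\mu'$-almost surely, Markov's inequality gives
$$\mu'(\zeta\le m+\Delta/2)\le\frac{14\rho_k}\Delta\le0.14,\qquad \mu(\zeta>m+\Delta/2)\le\frac{2(a+7\rho_k)}\Delta\le0.14 .$$
So the two laws of $(z_0,\dots,z_k)$ are at total variation distance at least $0.72$. Lemma 2(b) bounds this distance by $1/2$, a contradiction.

On the other hand, (8) and Markov's inequality give
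$$\Gamma(-\Delta/c_k)\le-\log(1-c_k/100)\le c_k/4.$$
Thus $\Gamma$ rises by at least $c_k/4$ on $[-\Delta/c_k,\Delta]$, an interval of length at most $2\Delta/c_k$. By convexity and (8),
$$\mu(\xi-m\ge\Delta+b)\le\exp\big(-c_k^2b/(8\Delta)\big)\qquad(b\ge0).$$
The same argument applies to $-u$. Integrating the two tail bounds gives $s\le C\Delta/c_k^2$. ∎

Let $Z_K$ be the symmetric convex body with support function
$$h_{Z_K}(v)=\tfrac12\mathbb E_{\mu_K}|v\cdot(Y-m_K)|=\mathbb E_{\mu_K}\big(v\cdot(Y-m_K)\big)_+ .$$
For $\theta\ge0$ define
$$S_K(\theta)=m_K+\theta Z_K,\qquad L_K(y)=\inf\{\theta\ge0:y\in S_K(\theta)\}.$$
Thus $S_K(\theta)$ is the section of the epigraph of $L_K$ at height $\theta$. Almost surely $(v\cdot(Y-m_K))_+\le h_K(v)-v\cdot m_K$. Taking expectations shows that
$$S_K(\theta)\subseteq K\qquad(0\le\theta\le1).\tag{9}$$

**Proposition 6 (epigraph inclusion).** There is an absolute constant $\varepsilon_*\in(0,1]$ with the following property. Put
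$$\varepsilon_k=\varepsilon_*c_k^{13},\qquad r_k=30\rho_k .$$
If $1\le k\le n$ and $P(K')-P(K)\le\varepsilon_k$, then
$$S_K(\theta)\subseteq S_{K'}(\theta+2^{-k})+r_kB\qquad(0\le\theta\le1).$$

*Proof.* By Lemma 2(b), we can couple $z\sim\mu$ and $z'\sim\mu'$ so that their coordinates $0,\dots,k$ agree outside an event of probability $p$, where $\sqrt p\le\varepsilon_*^{1/4}c_k^3$. Let $\delta=\mathbb E|\xi(z)-\xi(z')|$. Then
$$|m-m'|\le\delta,\qquad|a-a'|\le2\delta.\tag{10}$$

Where those coordinates agree, the function $\zeta$ of Lemma 4 satisfies $\zeta(z)=\zeta(z')$. On the remaining event we use Cauchy–Schwarz. This gives
$$\delta\le14\rho_k+\sqrt p\,\big(s+s'+|m-m'|\big).$$
Apply Lemma 5 to $K$ and to $K'$, and use (10):
$$\delta\le14\rho_k+C\varepsilon_*^{1/4}c_k\,(a'+\delta+\rho_k).$$
Choose $\varepsilon_*$ so that $C\varepsilon_*^{1/4}\le1/8$. Since $c_k\le2^{-k}\le1/2$, rearranging gives $\delta\le15\rho_k+2^{-k}a'/4$. By (10), for $0\le\theta\le1$,
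$$m+\tfrac12\theta a\le m'+\tfrac12\theta a'+2\delta\le m'+\tfrac12(\theta+2^{-k})a'+r_k .$$
The outer expressions are the support functions at $u$ of the two sets in the statement. Since $u$ was an arbitrary dual unit vector, the inclusion follows. ∎

In Case B we need a sharper estimate for the centres.

**Lemma 7.** In Case B, if $K'\subseteq K\subseteq RB$, then for every $\lambda\ge1$,
$$\|m_K-m_{K'}\|\le R\big(4\lambda\varepsilon+e^{-\lambda^2}\big).$$

*Proof.* For $v\in\mathbb R^d$,
$$U_K(z_0-v,z_1,\dots,z_n)=U_K(z)-v\cdot(z_0-\beta Y)+\tfrac12|v|^2.\tag{11}$$
Translating $z_0$ does not change $F$. So Lemma 2(a) and Jensen's inequality give
$$0\le-v\cdot\mathbb E_\mu(z_0-\beta Y)+\tfrac12|v|^2\qquad\text{for all }v.$$
Hence $\mathbb E_\mu z_0=\beta m_K$. Likewise $\mathbb E_{\mu'}z_0=\beta m_{K'}\in B$.

Now take $v=\lambda u$ in (11). We have $|u|\le1$, and $\beta Y\in B$ wherever $U_K$ is finite. Therefore
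$$U_K^{(0)}(z_0-\lambda u)\le U_K^{(0)}(z_0)-\lambda u\cdot z_0+\lambda+\lambda^2/2.$$
Exponentiating the negatives of both sides and integrating gives
$$\mathbb E_\mu e^{\lambda u\cdot z_0}\le e^{\lambda+\lambda^2/2}.\tag{12}$$

Let $\mu_0,\mu_0'$ be the two laws of $z_0$. Since $U_{K'}^{(0)}\ge U_K^{(0)}$, we have $\mu_0\ge e^{-\varepsilon}\mu_0'$. If $\varepsilon=0$, the laws agree and we are done.

Otherwise $\mu_0=(1-p)\mu_0'+p\mu_0''$ for a probability measure $\mu_0''$, where $p=1-e^{-\varepsilon}\le\varepsilon$. By (12) and Jensen's inequality,
$$\mathbb E_{\mu_0''}\,u\cdot z_0\le1+\lambda/2+\lambda^{-1}\log(1/p).$$
Consequently
$$\beta\,u\cdot(m_K-m_{K'})=p\big(\mathbb E_{\mu_0''}u\cdot z_0-\mathbb E_{\mu_0'}u\cdot z_0\big)\le p\big(2+\lambda/2+\lambda^{-1}\log(1/p)\big).$$
Finally use $p\log(1/p)\le p\lambda^2+e^{-\lambda^2}$ and take the supremum over $u$. ∎

## 5. The algorithm and the upper bounds

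By (6) and scaling, it suffices to chase nested compact convex sets $K_t\subseteq\frac R2B$.

Write $P_t$, $m_t$ and $S_t(\theta)$ for the objects attached to the padded request $K_t+\kappa B$. By Lemma 3, the nondecreasing sequence $P_t$ stays in an interval of length
$$\Lambda=15d\quad\text{(Case A)},\qquad\Lambda=w+15\quad\text{(Case B)}.$$

For $q\le k\le n$, a *$k$-epoch* is a maximal interval of times on which $\lfloor P_t/\varepsilon_k\rfloor$ is constant. There are at most $3\Lambda/\varepsilon_k$ of them. Since $\varepsilon_k=2^{13}\varepsilon_{k+1}$, every $(k+1)$-epoch lies in a $k$-epoch. For the current time $t$, let $t_k$ be the first time of its $k$-epoch, so that $t_q\le\dots\le t_n\le t$.

Define heights $\theta_q=0$ and $\theta_{k+1}=\theta_k+2^{-k}$. All of them are below $1$.

**Algorithm.** At time $t$:

1. Set $y_q(t)=m_{t_q}$.
2. For $k=q,\dots,n-1$, let $y_{k+1}(t)$ be a point of $S_{t_{k+1}}(\theta_{k+1})$ nearest to $y_k(t)$. Choose it at time $t_{k+1}$ and keep it throughout that $(k+1)$-epoch.
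3. Move to $x_t=\operatorname{st}\big(K_t\cap(y_n(t)+2r_nB)\big)$.

The algorithm is deterministic and uses only the requests already seen.

**Feasibility.** We have $y_k(t)\in S_{t_k}(\theta_k)$, and the potential rises by less than $\varepsilon_k$ within a $k$-epoch. Proposition 6 therefore gives
$$\|y_{k+1}(t)-y_k(t)\|\le r_k.$$
It also shows that $y_n(t)$ is within $r_n$ of $S_t(\theta_{n+1})$, which lies in $K_t+\kappa B$ by (9). Since $\kappa\le d\,2^{-15n}\le r_n$, the set in step 3 is nonempty. Hence $x_t\in K_t$.

**Cost of the corrections.** For a sequence $y(t)$ write $\operatorname{len}(y)=\sum_{t\ge2}\|y(t)-y(t-1)\|$. By the choice of $q$,
$$\frac{r_k}{\varepsilon_k}=\frac{60}{\varepsilon_*}\,\tau^{-14}2^{-k}\le C\,2^{q-k}.$$
The sequence $y_{k+1}-y_k$ is constant on $(k+1)$-epochs and has norm at most $r_k$. Hence
$$\sum_{k=q}^{n-1}\operatorname{len}(y_{k+1}-y_k)\le\sum_{k=q}^{n-1}2r_k\cdot\frac{3\Lambda}{\varepsilon_{k+1}}\le C\Lambda .$$

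Within an $n$-epoch, the sets in step 3 are nested and lie in one ball of radius $2r_n$. By (5), $x-y_n$ has length at most $4d^2r_n$ there. Between epochs it jumps by at most $4r_n$. By the choice of $n$,
$$\operatorname{len}(x-y_n)\le(4d^2+4)r_n\cdot\frac{3\Lambda}{\varepsilon_n}\le Cd^22^{q-n}\Lambda\le C\Lambda.$$
The first move costs at most $R/2$. So the total cost is at most
$$R/2+\operatorname{len}(y_q)+C\Lambda.\tag{13}$$

**Case A.** Here $\rho_0=2$, $q=1$, and $\varepsilon_q$ is an absolute constant. Apply Lemma 4 between the starting times of consecutive $q$-epochs and sum:
$$\operatorname{len}(y_q)\le4\cdot\frac{3\Lambda}{\varepsilon_q}+2\Lambda\le Cd.$$
Thus (13) is at most $Cd$. Rescaling from $\frac R2B$ to $B$ gives cost at most $2Cd/R=4CV$. By (6), $N(X)=O(V(X))$.

**Case B.** Take $\lambda=\sqrt{\log(1/\varepsilon_q)}$, so that $1\le\lambda\le C\sqrt{\log d}$. Apply Lemma 7 between the starting times of consecutive $q$-epochs and sum:
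$$\operatorname{len}(y_q)\le R\Big(4\lambda\Lambda+\varepsilon_q\cdot\frac{3\Lambda}{\varepsilon_q}\Big)\le CR\Lambda\sqrt{\log d}.$$
Divide (13) by $R/2$, and use $R\ge1/4$ and $\Lambda\le16w$. By (6), $N(X)=O(w(X)\sqrt{\log d})$.

## 6. The lower bounds

The next lemma combines the hypercube adversary of [FL] with a Dvoretzky–Rogers selection of directions.

**Lemma 8.** Fix any Euclidean coordinates on $X$. Let $A$ be a symmetric matrix and let $\Sigma\in\operatorname{conv}\{uu^{\mathsf T}:\|u\|_*\le1\}$. If $\lambda_1\ge\dots\ge\lambda_d$ are the eigenvalues of $A\Sigma A$, then
$$N(X)\,\mathbb E\|AG\|\ge\sqrt{2/\pi}\ \sum_{i=1}^d\Big(\sum_{j\ge i}\lambda_j\Big)^{1/2}.$$

*Proof.* We construct orthonormal vectors $e_1,\dots,e_d$ in order. Let $\Pi_i$ be the orthogonal projection onto the complement of $e_1,\dots,e_{i-1}$. Choose $u_i$ in the dual unit ball to maximize $s_i=|\Pi_iAu_i|$. Choose a unit vector $e_i$ in the range of $\Pi_i$ with $\Pi_iAu_i=s_ie_i$. Averaging over a representation of $\Sigma$ gives
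$$s_i^2\ge\operatorname{tr}(\Pi_iA\Sigma A)\ge\sum_{j\ge i}\lambda_j,$$
because $\Pi_i$ has rank $d-i+1$.

Take independent fair signs $\omega_i$ and put $y^*=A\sum_i\omega_ie_i$. Request
$$K_i=\{y:\ u_j\cdot y=u_j\cdot y^*\text{ for all }j\le i\},\qquad i=1,\dots,d.$$
The number $u_i\cdot y^*$ equals $s_i\omega_i$ plus a function of $\omega_1,\dots,\omega_{i-1}$. So the player's point $x_{i-1}$ is determined by these earlier signs, and
$$\mathbb E\|x_i-x_{i-1}\|\ge\mathbb E|u_i\cdot y^*-u_i\cdot x_{i-1}|\ge s_i.$$

The offline cost is at most $\|y^*\|$. Write $G=\sum_i\omega_i|g_i|e_i$ with independent standard Gaussians $g_i$. Jensen's inequality in the $|g_i|$ gives $\mathbb E\|AG\|\ge\sqrt{2/\pi}\,\mathbb E\|y^*\|$, and the lemma follows. ∎

The requests do not depend on the player's moves, so the lemma also applies to randomized algorithms.

**Lower bound in Theorem A.** For this paragraph only, use coordinates in which the Euclidean ball is the John ellipsoid of $B$. John's decomposition of the identity allows $\Sigma=I/d$. Take $A=I$. Then $\mathbb E\|G\|\le\sqrt d$ and $\sum_{i=1}^d\sqrt{i/d}\ge2d/3$. Hence
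$$N(X)\ge\tfrac23\sqrt{2/\pi}\,\sqrt d\ge\tfrac12\sqrt d.$$

**Lower bound in Theorem B.** Return to the coordinates of §2, and write $h=h_B$. The gradient $\nabla h$ exists almost everywhere and lies in $B$. Put
$$A=\mathbb E[\nabla h(G)G^{\mathsf T}].$$
By homogeneity, $\operatorname{tr}A=w$. By (4), $\mathbb E\|AG\|\le C\log d$.

For any matrix $H$, the derivative of $\mathbb Eh(e^{tH}G)$ at $t=0$ is $\langle H,A\rangle=\sum_{i,j}H_{ij}A_{ij}$. It vanishes for antisymmetric $H$, by rotation invariance. Thus $A$ is symmetric.

For symmetric $H$ put
$$f(t)=\max_{\|u\|_*\le1}|e^{-tH}u|.$$
The body $f(t)e^{tH}B$ contains the Euclidean unit ball, because its polar is contained in that ball. Minimality of $w$ gives
$$f(t)\,\mathbb Eh(e^{tH}G)\ge w.\tag{14}$$
Together with (2), this forces $f(0)=1$, so (14) is an equality at $t=0$.

Let $\mathcal U=\{u:\|u\|_*=|u|=1\}$, the compact set of maximizers at $t=0$. By the usual formula for differentiating a maximum, the right derivative of $f$ at $0$ is $-\min_{u\in\mathcal U}u^{\mathsf T}Hu$. Differentiating (14) therefore gives
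$$\langle H,A/w\rangle\ge\min_{u\in\mathcal U}\langle H,uu^{\mathsf T}\rangle\qquad\text{for all symmetric }H.$$
By separation, $\Sigma=A/w$ lies in $\operatorname{conv}\{uu^{\mathsf T}:u\in\mathcal U\}$.

Let $\alpha_1\ge\dots\ge\alpha_d\ge0$ be the eigenvalues of $A$, and put $\alpha_j=0$ for $j>d$. The $i$-th summand in Lemma 8 is
$$b_i=\Big(\frac1w\sum_{j\ge i}\alpha_j^3\Big)^{1/2}\ge\Big(\frac{i\,\alpha_{2i-1}^3}w\Big)^{1/2}.$$
By Hölder's inequality,
$$w\le2\sum_{i=1}^d\alpha_{2i-1}\le2\sum_{i=1}^d(w/i)^{1/3}b_i^{2/3}\le2w^{1/3}(1+\log d)^{1/3}\Big(\sum_ib_i\Big)^{2/3}.$$
Thus $\sum_ib_i\ge w/\sqrt{8(1+\log d)}$. Lemma 8 now gives $N(X)\ge w/(C\log^{3/2}d)$. This completes the proof of Theorem B. ∎

## 7. Strong convexity, $\ell_p$ spaces and the counterexample

Let $\psi$ be $1$-strongly convex, with values in $[0,D]$ on $B$. Every $B$-valued martingale satisfies
$$\mathbb E\psi(M_t)\ge\mathbb E\psi(M_{t-1})+\tfrac12\mathbb E\|M_t-M_{t-1}\|^2.$$
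Summing gives
$$\sum_t\mathbb E\|M_t-M_{t-1}\|^2\le2D.\tag{15}$$
By Cauchy–Schwarz, $V(X)\le\sqrt{2d\,D(X)}$. This completes the proof of Theorem A. ∎

**The spaces $\ell_p^d$.** We use the standard $1$-strongly convex functions listed in [BKLLS, §5].

* For $p\ge2$, the function $\frac12|x|^2$ gives $D\le\frac12d^{1-2/p}$. Hence $V\le d^{1-1/p}$.
* For $1<p\le2$, the function $\|x\|_p^2/(2(p-1))$ gives $D\le1/(2(p-1))$. Hence $V\le\sqrt{d/(p-1)}$.
* For $d\ge3$, the $\ell_1$ norm is within a factor $e$ of the $\ell_p$ norm with $p=1+1/\log d$. Hence $V(\ell_1^d)=O(\sqrt{d\log d})$.

This proves the table in §1.

**Proof of Corollary C.** Let $k=\lfloor\sqrt d\rfloor$, and let $X$ have unit ball $[-1,1]^k\times B_2^{d-k}$, where $B_2^{d-k}$ is a Euclidean unit ball. This body contains the Euclidean unit ball of $\mathbb R^d$, so $w(X)\le k+\sqrt d\le2\sqrt d$. Theorem B gives $N(X)=O(\sqrt{d\log d})$.

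Now consider the martingale that starts at $0$ and sets the first $k$ coordinates to independent fair signs, one at a time. It stays in the unit ball and has $k$ steps of norm $1$. By (15), $D(X)\ge k/2$. Hence $\sqrt{d\,D(X)}=\Omega(d^{3/4})$. ∎
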